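\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\C}{\mathcal C}
\newcommand{\s}{\mathfrak s}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

\title{Polynomial mixing of CM points and non-vanishing of\\
ring class twists $L(E/K,\chi,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
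\maketitle

\begin{abstract}
We prove the Michel--Venkatesh mixing conjecture with a power saving,
uniformly in the shift, for CM points whose conductor has a prime factor of
intermediate size. The result is unconditional and holds for every rational
quaternion algebra. As an application, let $E/\Q$ be an elliptic curve and
$K$ an imaginary quadratic field in the definite setting, where the root
number is $+1$. We show that $L(E/K,\chi,1)\neq0$ for $100\%$ of the ring
class characters $\chi$, ordered by conductor. More precisely, outside a set
of conductors $c$ of arbitrarily small density, every character of order at
least $c^{1-\delta}$ gives a nonzero value, and the rank of $E$ over the ring
class field is at most $c^{1-\delta/2}$. The proof averages over the local
torus at one prime $q\mid c$, which turns a correlation into a matrix
coefficient of $\mathrm{PGL}_2(\F_q)$. Expansion shows that few group elements
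give a large coefficient, and a lattice point count shows that CM points
seldom produce these elements.
\end{abstract}

\section{Introduction}

The class group of an imaginary quadratic order permutes the CM points of that
order. The Fourier coefficients of an automorphic form along this action are
essentially square roots of central values of Rankin--Selberg $L$-functions.
Duke's theorem \cite{Duke} says that a large orbit is equidistributed. The
mixing conjecture of Michel and Venkatesh \cite{MV06} predicts that a CM point
and its translate by a given class are also asymptotically independent, unless
the class contains an ideal of small norm. A strong enough rate would allow
one to average central values over a single Galois orbit of characters, and
hence to prove non-vanishing for individual characters.

Let $B$ be a quaternion algebra over $\Q$ of discriminant $N^-$, possibly
$M_2(\Q)$. Let $R$ be an Eichler order of level $N^+$, and put $N=N^+N^-$.
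With a hat denoting $\otimes\widehat\Z$, define
\[
\mathbb S=\{v\in B\otimes\R:v^2=-1\},\qquad
\X=B^\times\backslash\bigl(\mathbb S\times\widehat B^\times/\widehat R^\times\bigr),
\]
where $B^\times$ acts on $\mathbb S$ by conjugation. Thus $\X$ is a modular or
Shimura curve if $B$ is indefinite, and a finite union of quotients of spheres
if $B$ is definite. We give it the invariant probability measure. For a real
function $F$ on $\X$, let $\|F\|$ be $\sup|F|$ plus the supremum of the
Lipschitz constants of $v\mapsto F(v,b)$ on the components of $\mathbb S$.

Let $K\subset B$ be an imaginary quadratic field in which the primes dividing
$N^+$ split, and fix $v_K\in\mathbb S\cap(K\otimes\R)$. For $c$ prime to $N$,
put $\OO_c=\Z+c\OO_K$ and $D=|d_K|c^2$. The point $x=[v_K,b]$ is a CM point of
conductor $c$ if $K\cap b\widehat Rb^{-1}=\OO_c$. The group
$G_c=\mathrm{Pic}(\OO_c)=\widehat K^\times/K^\times\widehat\OO_c^\times$, of
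order $h$, acts by $x^\tau=[v_K,\tau b]$. For $\sigma\in G_c$, let
$\Nm(\sigma)$ be the least norm of an invertible integral ideal in the class
$\sigma$, and set
\[
\C(\sigma)=\frac1h\sum_{\tau\in G_c}F_1(x^\tau)F_2(x^{\sigma\tau}).
\tag*{(1.1)}
\]
The mixing conjecture asserts that $\C(\sigma)\to\int F_1\int F_2$ as
$\Nm(\sigma)\to\infty$.

Progress on this conjecture came in several stages. In 2013 Ellenberg, Michel,
and Venkatesh treated the sphere for $\Nm(\sigma)\leq D^{1/2-\eta}$, assuming
that a fixed prime splits \cite{EMV}. In 2019 Khayutin reached all shifts,
assuming two fixed split primes and no exceptional zero \cite{Khayutin}. In
2022 Blomer, Brumley, and Khayutin obtained a logarithmic rate for fundamental
discriminants under GRH \cite{BBK}. In 2026 Blomer, Brumley, and
Radziwi\l\l{} \cite{BBR} and Kim, Wieser, and Yang \cite{KWY} solved closely
related problems. Most recently K.-S.~Kim proved the conjecture for all orders
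and all quaternion algebras, without a rate \cite{Kim}.

The non-vanishing problem has a parallel history. For conductors that are
powers of a fixed prime, it was solved by Rohrlich in 1984 for CM curves
\cite{Rohrlich}, and by Vatsal and Cornut in 2002 \cite{Vatsal,Cornut}. Also in
2002, Chinta proved non-vanishing for all Dirichlet twists of large prime
conductor $p$ and order at least $p^{7/8+\epsilon}$ \cite{Chinta}. Much less
has been known for ring class characters when the ramified primes vary. In 2007
Michel and Venkatesh found $D^{\delta}$ non-vanishing class group twists, for a
small $\delta>0$ \cite{MV07}, and in 2011 Templier treated the odd sign
\cite{Templier}. In 2020 Burungale and Tian showed over CM fields that the
number of such twists tends to infinity \cite{BT}. In 2026 Zhang studied sums
of boundedly many conjugates of Heegner points of large conductor
\cite{Zhang}.

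The obstacle is that $G_c$ is typically far from cyclic. A Galois orbit is then
a thin subset of the dual group, and an average over it is a sum of a growing
number of correlations (1.1), with shifts of unrestricted norm. A qualitative
mixing theorem does not control such a sum. Our purpose is to supply a power
saving. As far as we know, the two results below give the first power saving
valid for every shift, and the first positive proportion of non-vanishing ring
class twists ordered by conductor. Write $c^\flat$ for the product of the
primes that divide $c$ exactly once.

\begin{theorem}
There is an absolute constant $\delta_0>0$ with the following property. If $q$
is a prime factor of $c$ with $q^5\leq c^\flat$, then for every
$\sigma\in G_c$ and every $\epsilon>0$,
\[
\C(\sigma)=\int_\X F_1\int_\X F_2
+O_{R,\epsilon}\Bigl(\bigl(\Nm(\sigma)^{-1/3}+D^\epsilon q^{-\delta_0}\bigr)
\|F_1\|\,\|F_2\|\Bigr).
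\tag*{(1.2)}
\]
\end{theorem}

The field $K$ may vary. If $q\geq D^\eta$, the saving is
$\Nm(\sigma)^{-\eta\delta_0}$, since $\Nm(\sigma)\leq\sqrt D$. For fixed $K$,
such a $q$ exists outside a set of conductors whose upper density tends to $0$
with $\eta$ (Lemma 8.1). The theorem says nothing about prime or prime-power
conductors, or about maximal orders; see Section 9.

Now let $E/\Q$ be an elliptic curve of conductor $N$, and let $K$ be a fixed
imaginary quadratic field with $(d_K,N)=1$. Write $N=N^+N^-$, where the primes
dividing $N^+$ split in $K$ and those dividing $N^-$ are inert. We impose the
usual definite hypothesis:
\[
N^-\text{ is squarefree and has an odd number of prime factors}.
\tag*{(1.3)}
\]
Let $K[c]$ be the ring class field, whose degree is $c^{1+o(1)}$. The function
$L(E/K,\chi,s)$ always refers to the primitive character inducing $\chi$.

\begin{theorem}
Assume (1.3). For every $\epsilon>0$ there is $\delta>0$ such that, when $X$ is
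large, all but at most $\epsilon X$ of the integers $c\leq X$ prime to $N$ have
the following properties.
\begin{enumerate}
\item[(i)] $L(E/K,\chi,1)\neq0$ for every character $\chi$ of $G_c$ of order at
least $c^{1-\delta}$.
\item[(ii)] At most $c^{1-\delta/2}$ characters of $G_c$ satisfy
$L(E/K,\chi,1)=0$.
\item[(iii)] $\rank E(K[c])\leq c^{1-\delta/2}$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Assume (1.3). Among the ring class characters of $K$ of conductor at most $X$
and prime to $N$, the proportion with $L(E/K,\chi,1)\neq0$ tends to $1$ as
$X\to\infty$.
\end{corollary}

\begin{proof}
There are $O(c)$ characters of conductor exactly $c$. For large squarefree $c$
prime to $6Nd_K$ there are $\gg\prod_{\ell\mid c}(\ell-2)$ of them, so the
family has $\gg X^2$ members. By Theorem 1.2(ii), the number of vanishing
values is $O(\epsilon X^2+X^{2-\delta/2})$, and $\epsilon$ is arbitrary.
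\end{proof}

Here is the idea of the proof. Up to two points, the orbit of a CM point under
the local torus at $q$ is the set of neighbours of a vertex in the
Bruhat--Tits tree, that is, a projective line over $\F_q$. On this orbit the
shift acts through some $g\in\mathrm{PGL}_2(\F_q)$, and the correlation becomes
a matrix coefficient at $g$. The flattening theorem of Bourgain and Gamburd
\cite{BG}, which rests on Helfgott's product theorem \cite{Helfgott}, implies
that at most $q^{9/8}$ elements $g$ give a large coefficient. On the other
hand, each $g$ lifts to a quaternion of norm $O(q^{3/2})$. Counting such
quaternions shows that a given $g$ occurs with probability at most about
$q^{-6/5}$. The gap between $9/8$ and $6/5$ yields the power saving.

Several ingredients have precedents. Shifts of small norm are treated on a
Hecke correspondence, as in \cite{EMV,BBK}. Our count is a variant of
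Khayutin's expansion of the correlation with such a correspondence
\cite{Khayutin}, with a congruence condition in place of his sieve. Kim
\cite{Kim} also compares a small set of exceptional level structures with a
non-concentration bound, but he averages over split primes. Bourgain applied
expansion to incidences of M\"obius maps in \cite{Bourgain}. For unipotent
flows, polynomial rates are due to Lindenstrauss, Mohammadi, and Wang
\cite{LMW}. Galois averaging is used as in \cite{Rohrlich,Vatsal,Chinta}.

Section 2 contains estimates for heights and Hecke operators, and Section 3
contains the input from expansion. Shifts of small norm are evaluated in
Section 4. The quaternions are counted in Section 5, and Section 6 completes
the proof of Theorem 1.1. The Galois average is evaluated in Section 7, and
Theorem 1.2 is proved in Section 8. Section 9 states what remains open.

\subsection{Notation and Standing Assumptions}

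Implied constants may depend on $R$ and on the small number $\epsilon$, whose
value may change from line to line. In Sections 7 and 8 they may also depend on
$E$ and $K$. The letters $\ell,q,r$ denote primes. We write $\OO=\OO_c$ and
$G=G_c$, and we use Siegel's bound $h\gg D^{1/2-\epsilon}$. An integral ideal is
\emph{primitive} if it is divisible by no rational integer greater than $1$.

In Sections 2--6 we assume that $\|F_1\|,\|F_2\|\leq1$, that $q\mid c$ and
$q^5\leq c^\flat$, and that $q$ is large; for bounded $q$, (1.2) is trivial. Put
\[
Y=q^{1/100},\qquad Z=q^{8/5}.
\]
The genus of $R$ has finitely many conjugacy classes. After conjugating $K$ and
translating $F_1,F_2$ on the right, we may therefore assume that $x=[v_K,1]$
and $K\cap R=\OO$.

For $\ell\nmid N$ we identify $B_\ell$ with $\End(K_\ell)$ and $R_\ell$ with
$\End(\OO_\ell)$. This is possible because proper ideals of a quadratic order
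are locally principal. An element $b\in B_\ell^\times$ gives the vertex
$b\OO_\ell$ of the tree of lattices up to homothety. The operator $T_\ell$ sums
over the $\ell+1$ neighbours, and $T_m=\prod_{\ell\mid m}T_\ell$ for squarefree
$m$. If $\ell\mid c$, we call $\tau\OO_{c/\ell,\ell}$ the \emph{parent} of
$\tau\OO_\ell$. The group
\[
V_\ell=\OO_{c/\ell,\ell}^\times/\OO_\ell^\times
\]
acts freely on $\OO_\ell$, and the orbit consists of all but at most two of the
neighbours of the parent. If $\ell\,\|\,c$, the missing neighbours are the
ideals of $\OO_{K,\ell}$ of norm $\ell$.

If $B=M_2(\Q)$, let $\hgt(z)$ be the imaginary part of the image of $z$ in the
standard fundamental domain for $\mathrm{SL}_2(\Z)$. Otherwise $\X$ is compact,
and we put $\hgt(z)=1$.

\section{Two Preliminary Lemmas}

\begin{lemma}
Let $z=[v_K,b]$ have conductor $c_1\mid c$. The proportion of $\tau\in G$ with
$\hgt(z^\tau)>Y$ is $O(D^\epsilon/Y)$.
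\end{lemma}

\begin{proof}
We may assume that $B=M_2(\Q)$. Put $D_1=|d_K|c_1^2$. The images of the points
$z^\tau$ run uniformly over the reduced primitive forms of discriminant $-D_1$.
A form with first coefficient $a$ has height $\sqrt{D_1}/(2a)$. The number of
forms with $a\leq A\leq\sqrt{D_1}$ is
$\ll\sum_{a\leq A}a^\epsilon(a,D_1)^{1/2}\ll AD^\epsilon$. Take
$A=\sqrt{D_1}/Y$ and apply Siegel's bound.
\end{proof}

\begin{lemma}
Let $U=\prod U_\ell$ be an open subgroup of $\widehat R^\times$ of index $J$
that contains $\widehat\Z^\times$ and satisfies $\nrd U=\widehat\Z^\times$. Let
$\X_U$ be the corresponding cover of $\X$, and let $\Phi$ be a function on
$\X_U$ with mean zero and $\|\Phi\|\ll1$. Suppose that $m$ is squarefree and
prime to $N$, and that $U_\ell=R_\ell^\times$ for $\ell\mid m$. Then
\[
T_m\Phi(z)\ll(J\hgt(z))^{1/4}m^{13/16}.
\tag*{(2.1)}
\]
\end{lemma}

\begin{proof}
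The condition on $\nrd U$ excludes all one-dimensional automorphic
representations except the trivial one. By the Jacquet--Langlands
correspondence and the Kim--Sarnak bound \cite{KS}, the norm of $T_m$ on
functions of mean zero is $\ll m^{1/2+7/64+\epsilon}$. Hence
$\Theta=T_m\Phi/\prod_{\ell\mid m}(\ell+1)$ satisfies $\|\Theta\|\ll1$ and
$\|\Theta\|_2\ll m^{-25/64+\epsilon}$.

We have $|\Theta|\geq|\Theta(z)|/2$ on a disc about $z$ of radius
$\asymp|\Theta(z)|$. This disc maps to $\X_U$ with multiplicity $O(\hgt(z))$, so
its image has measure $\gg|\Theta(z)|^2/(J\hgt(z))$. Therefore
$|\Theta(z)|^4\ll J\hgt(z)\|\Theta\|_2^2$. Since $25/128>3/16$, (2.1) follows.
\end{proof}

\section{Large Correlations on the Projective Line}

We use the following case of \cite[Proposition 2]{BG}, in which $\|\cdot\|_2$
refers to counting measure. There is an absolute $\kappa>0$ such that, for large
$q$, every symmetric probability measure $\nu$ on $\mathrm{SL}_2(\F_q)$ with
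\[
\nu(aH)<q^{-1/10}\quad\text{for every coset $aH$ of every proper subgroup $H$}
\tag*{(3.1)}
\]
and $\|\nu\|_2>q^{-7/5}$ satisfies $\|\nu*\nu\|_2<q^{-\kappa}\|\nu\|_2$.
Condition (3.1) is inherited by convolution powers. By iteration, there is an
absolute integer $k$ such that every symmetric $\nu$ satisfying (3.1) has
\[
\|\nu^{*k}\|_2\leq q^{-7/5}.
\tag*{(3.2)}
\]
From now on $\delta_0=\min(1/100,1/(6k))$, and $\mathbb E$ denotes the average
over $y\in\mathbb P^1(\F_q)$.

\begin{lemma}
Let $\phi_1,\phi_2:\mathbb P^1(\F_q)\to[-1,1]$. At most $q^{9/8}$ elements
$g\in\mathrm{PGL}_2(\F_q)$ satisfy
\[
\bigl|\mathbb E\,\phi_1(y)\phi_2(gy)-\mathbb E\phi_1\,\mathbb E\phi_2\bigr|
>q^{-\delta_0}.
\tag*{(3.3)}
\]
\end{lemma}

\begin{proof}
Suppose not. Subtract the means, so that $\mathbb E\phi_i=0$ and
$|\phi_i|\leq2$. After replacing $\phi_2$ by $\pm\phi_2\circ g_0$ for a suitable
$g_0$, we obtain a set $S\subset\mathrm{SL}_2(\F_q)$ with $|S|\gg q^{9/8}$ on
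which $\mathbb E\,\phi_1(y)\phi_2(gy)>q^{-\delta_0}$.

We claim that $|S\cap aH|\ll q^{1+2\delta_0}$ for every proper subgroup $H$. By
Dickson's classification, either $|H|\ll q$ or $H$ fixes a point of
$\mathbb P^1(\F_q)$. In the second case, after composing $\phi_1$ and $\phi_2$
with M\"obius maps, we may suppose that $aH$ acts by affine maps
$y\mapsto uy+w$. Let $\widehat\phi_i$ be the normalized Fourier transform of the
restriction of $\phi_i$ to $\F_q$. Then $\widehat\phi_i(0)\ll1/q$, and
\[
\mathbb E\,\phi_1(y)\phi_2(uy+w)
=\sum_{j\neq0}\widehat\phi_1(-ju)\widehat\phi_2(j)e^{2\pi ijw/q}+O(1/q).
\]
By Parseval's identity, the sum of the squares of these numbers over all
$(u,w)$ is $O(q)$. The claim follows.

Let $\mu$ be the uniform probability measure on $S$, let
$\check\mu(g)=\mu(g^{-1})$, and put $\nu=\check\mu*\mu$. Since
$1/8-2\delta_0>1/10$, the claim shows that $\nu$ satisfies (3.1). The functions
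of mean zero on $\mathbb P^1(\F_q)$ form an irreducible representation $\rho$ of
dimension $q$, and $\rho(\nu)=\rho(\mu)^*\rho(\mu)$. Plancherel's formula and
(3.2) give
\[
q\,\|\rho(\mu)\|^{4k}\leq q^3\|\nu^{*k}\|_2^2\leq q^{1/5}.
\]
Averaging over $S$, we conclude that $q^{-\delta_0}<4q^{-1/(5k)}$, which is false
for large $q$.
\end{proof}

\section{Evaluation of $\C(\sigma)$ for Shifts of Small Norm}

Let $\s=K\cap t\widehat\OO$ be a primitive invertible ideal, where $t_\ell=1$
for $\ell\nmid\Nm\s$. Put $U=\widehat R^\times\cap t\widehat R^\times t^{-1}$ and
\[
M(\s)=\int_{\X_U}F_1(v,b)F_2(v,bt).
\]
Since $\s$ is primitive, $t_\ell$ moves a vertex a distance $v_\ell(\Nm\s)$ when
$\ell\nmid N^-$, while $v_\ell(\Nm\s)\leq1$ when $\ell\mid N^-$. The standard
bound for matrix coefficients of vectors of fixed level saves a factor
$(\Nm\s)^{1/2-7/64-\epsilon}$ on functions of mean zero; see \cite{KS} and
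\cite[Section 9.1]{Venkatesh}. Thus
\[
M(\s)=\int_\X F_1\int_\X F_2+O\bigl((\Nm\s)^{-1/3}\bigr).
\tag*{(4.1)}
\]

\begin{proposition}
If $\Nm\s\leq q^2$, then $\C([\s])=M(\s)+O(D^\epsilon q^{-1/100})$.
\end{proposition}

\begin{proof}
Let $\Phi(v,b)=F_1(v,b)F_2(v,bt)-M(\s)$. Then $\C([\s])-M(\s)$ is the average of
$\Phi(v_K,\tau)$ over $\tau\in G$. The index of $U$ is
$J\ll(\Nm\s)^{1+\epsilon}$. Moreover, $\nrd U=\widehat\Z^\times$. Indeed,
$U_\ell$ is the unit group of an Eichler order for $\ell\nmid N$, equals
$R_\ell^\times$ for $\ell\mid N^-$, and contains the split unit group
$\OO_{K,\ell}^\times$ for $\ell\mid N^+$.

Put $e=c^\flat/(c^\flat,\Nm\s)$, so that $e\geq q^3$ and $(e,\Nm\s)=1$. Let
$V=\prod_{\ell\mid e}V_\ell$, which has order $\gg e^{1-\epsilon}$. Choose
$p\in\widehat B^\times$, supported at the primes $\ell\mid e$, with
$p\OO_\ell=\OO_{K,\ell}$ at these primes. The description of the
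$V_\ell$-orbits in Section 1.1 gives
\[
\sum_{u\in V}\Phi(v_K,\tau u)
=\sum_{\Nm\mathfrak d\mid e}\mu(\Nm\mathfrak d)\,
(T_{e/\Nm\mathfrak d}\Phi)(v_K,\tau dp).
\tag*{(4.2)}
\]
Here $\mathfrak d$ runs over ideals of $\OO_K$, and $d$ is an id\`ele that
generates $\mathfrak d$ and is supported at the primes dividing its norm.

There are $O(e^\epsilon)$ terms, and each point $[v_K,\tau dp]$ has conductor
$c/e$. By Lemma 2.1, all these points have height at most $Y$, except for a
proportion $O(D^\epsilon/Y)$ of the $\tau$. For the remaining $\tau$, (2.1) and
(4.2) show that the average of $\Phi(v_K,\tau u)$ over $u\in V$ is
\[
\ll D^\epsilon(q^2Y)^{1/4}e^{-3/16}\leq D^\epsilon Y^{1/4}q^{-1/16}.
\]
The average over $\tau$ is unchanged by $\tau\mapsto\tau u$, and the result
follows.
\end{proof}

\section{A Count of Quaternions}

We first need a local statement about stable lattices.

\begin{lemma}
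Let $\Lambda^+\subset\Q_\ell^2$ be a lattice, let $\gamma\in M_2(\Q_\ell)$, and
let $a\geq1$. Let $\mathcal S$ be a nonempty set of $\gamma$-stable sublattices
$\Lambda\subset\Lambda^+$ with $\Lambda^+/\Lambda\cong\Z/\ell^a\Z$. Then there
are $\Lambda\in\mathcal S$ and $0\leq k\leq a$ such that
\[
|\mathcal S|\leq4\ell^k,\qquad
2\gamma\in\Z_\ell+\ell^k\End(\Lambda+\ell^{a-k}\Lambda^+).
\]
\end{lemma}

\begin{proof}
Fix a basis $e_1,e_2$ of $\Lambda^+$. After possibly interchanging these
vectors, at least half of the members of $\mathcal S$ have the form
$\Lambda_y=\Z_\ell(e_1+ye_2)+\ell^a\Lambda^+$, which depends only on
$y\bmod\ell^a$. If $\gamma=(g_{ij})$, its matrix in the basis
$e_1+ye_2,\ \ell^je_2$ is
\[
\begin{pmatrix}g_{11}+g_{12}y&\ell^jg_{12}\\
\ell^{-j}f(y)&g_{22}-g_{12}y\end{pmatrix},
\qquad f(y)=g_{21}+(g_{22}-g_{11})y-g_{12}y^2.
\tag*{(5.1)}
\]
Some $\Lambda_y$ is stable, so $\tr\gamma$, $\det\gamma$ and $\ell^ag_{12}$ are
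integral. It follows that $\Lambda_y$ is stable exactly when
$f(y)\in\ell^a\Z_\ell$, because the diagonal entries then have integral sum and
product.

Factoring $f$ over $\overline\Q_\ell$ and using the ultrametric inequality, we
see that the solutions $y\in\Z_\ell$ form a union of at most two balls. By
periodicity, we may take these to have radius at least $\ell^{-a}$. One of
them, say $y_0+\ell^{a-k}\Z_\ell$ with $\Lambda_{y_0}\in\mathcal S$, accounts
for at least a quarter of $\mathcal S$. Thus $|\mathcal S|\leq4\ell^k$.

Evaluating $f$ at $y_0$ and $y_0\pm\ell^{a-k}$ shows that
\[
\ell^{k-a}f(y_0),\quad 2f'(y_0),\quad 2\ell^{a-k}g_{12}\ \in\ \ell^k\Z_\ell.
\]
The diagonal entries of (5.1) at $y=y_0$ are integral and differ by $f'(y_0)$.
Taking $j=a-k$ in (5.1) completes the proof.
\end{proof}

Write $B=K\oplus K^\perp$, where $\beta z=\bar z\beta$ for $\beta\in K^\perp$ and
$z\in K$. We decompose $\gamma\in B$ accordingly as $\gamma=\alpha+\beta$. Let
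$\s=K\cap t\widehat\OO$ be an invertible integral ideal in the class $\sigma$.

\begin{proposition}
Suppose that $\Nm(\sigma)>q^2$, and let $n$ be an integer prime to $q$. Consider
the $\tau\in G$ for which there is $\gamma=\alpha+\beta\in B$ with
\[
\nrd\gamma=n\Nm\s,\qquad \nrd\alpha+|\nrd\beta|\leq Z\Nm\s,
\tag*{(5.2)}
\]
and such that $\gamma_0=\tau^{-1}t^{-1}\gamma\tau$ satisfies
\[
\gamma_0\in\widehat R,\qquad \gamma_{0,q}\in\Z_q+q\End(\OO_{c/q,q}).
\tag*{(5.3)}
\]
The number of these $\tau$ is $O(D^{1/2+\epsilon}q^{-6/5})$.
\end{proposition}

\begin{proof}
The condition depends only on the class of $\tau$. By (5.2) we may assume that
$|n|\leq Z<q^2$. If $\beta=0$, then $\alpha\in\s$, and $\alpha\s^{-1}$ is an
integral ideal of norm $n$ in the class $\sigma^{-1}$. This contradicts
$\Nm(\sigma^{-1})=\Nm(\sigma)>q^2$. Hence $\beta\neq0$, and so $\nrd\beta\neq0$.

We attach three integers to $\gamma$. Let $\lambda_1,\lambda_2$ be a reduced
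basis of $\s$, with $\nrd\lambda_i=A_i\Nm\s$. Then
\[
q^2<A_1=\Nm(\sigma)\leq A_2,\qquad A_1A_2\leq D.
\]
Write $\lambda_i=tz_i$ with $z_i\in\widehat\OO$, and $\nrd t=u\Nm\s$ with
$u\in\widehat\Z^\times$. Put $\vartheta=(D+\sqrt{-D})/2\in\OO$, and note that
\[
\vartheta\gamma_0-\gamma_0\vartheta=\sqrt{-D}\,\tau^{-1}t^{-1}\beta\tau.
\tag*{(5.4)}
\]
The rational numbers
\[
x_i=\frac{\tr(\alpha\bar\lambda_i)}{\Nm\s}=u\tr(\gamma_0\bar z_i),\qquad
m=\frac{D\nrd\beta}{\Nm\s}=u\nrd(\vartheta\gamma_0-\gamma_0\vartheta)
\tag*{(5.5)}
\]
are integers by (5.3). By (5.2),
\[
|x_i|\leq2\sqrt{ZA_i},\qquad 0<|m|\leq ZD.
\tag*{(5.6)}
\]

The pair $(x_1,x_2)$ determines $\alpha$, and hence $\nrd\beta$. By Hilbert's
Theorem 90, it determines $\gamma$ up to conjugation by $K^\times$. Fix one
$\gamma$ for each pair that occurs. Every class belonging to this pair has a
representative satisfying (5.3) with this $\gamma$. The number of such classes
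is therefore at most $\prod_\ell\nu_\ell$, where
\[
\nu_\ell=\#\{\tau\in K_\ell^\times/\Q_\ell^\times\OO_\ell^\times:
\tau^{-1}t^{-1}\gamma\tau\in R_\ell\}.
\]

We first count the images of these $\tau$ in
$K_\ell^\times/\Q_\ell^\times\OO_{K,\ell}^\times$. This group has one element if
$\ell$ is inert and two if $\ell$ is ramified. Suppose that $\ell$ splits; if
$\ell\mid N^+$, enlarge $R_\ell$ to a maximal order. By (5.4), the element
$\sqrt{-D}\,t^{-1}\beta$ preserves $\tau\OO_\ell$. It normalizes
$\OO_{K,\ell}$, so it also preserves $\tau\OO_{K,\ell}$. In the coordinates
$K_\ell=\Q_\ell^2$ it is antidiagonal, and its determinant has valuation
$v_\ell(m)$. It therefore preserves $\ell^j\Z_\ell\oplus\Z_\ell$ for exactly
$v_\ell(m)+1$ values of $j$. This bounds the number of images, and it bounds
$\nu_\ell$ itself when $\ell\nmid c$.

If $\ell^a\,\|\,c$ with $a\geq1$, let $k_\ell$ be the largest $k\leq a$ such
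that some $\tau$ counted by $\nu_\ell$ satisfies
\[
2\tau^{-1}t^{-1}\gamma\tau\in\Z_\ell+\ell^k\End(\OO_{c/\ell^k,\ell}).
\tag*{(5.7)}
\]
Apply Lemma 5.1 to $t^{-1}\gamma$ and $\Lambda^+=\tau\OO_{K,\ell}$, observing
that $\tau\OO_\ell+\ell^{a-k}\Lambda^+=\tau\OO_{c/\ell^k,\ell}$. It shows that
at most $4\ell^{k_\ell}$ elements lie over each image. Put
$e=\prod_{\ell\mid c}\ell^{k_\ell}$. Then $q\mid e$ by (5.3), and the divisor
bound gives
\[
\prod_\ell\nu_\ell\ll D^\epsilon e.
\tag*{(5.8)}
\]

It remains to count the pairs $(x_1,x_2)$ with a given value of $e$. Let
$\ell^k\,\|\,e$, let $\gamma'$ be the element in (5.7), and put
$\theta=\tr\gamma'$. Both $\gamma'$ and $\OO_\ell$ lie in
$\Z_\ell+\ell^k\End(\OO_{c/\ell^k,\ell})$. For $z\in\OO_\ell$, direct expansion
gives
\[
2\tr(\gamma'\bar z)\equiv\theta\tr z,\qquad
\theta^2\equiv4\nrd\gamma'\pmod{\ell^{2k}},
\]
and $\ell^{4k}\mid\nrd(\vartheta\gamma'-\gamma'\vartheta)$. By (5.5), these
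statements become
\[
4x_i\equiv u\theta\tr z_i,\qquad \theta^2\equiv16n/u\pmod{\ell^{2k}},
\qquad \ell^{4k}\mid4m.
\tag*{(5.9)}
\]
Here $u$ and $z_i$ do not depend on $\gamma$. Counting the square roots
$\theta$, we find that $(x_1,x_2)$ lies in one of $O(D^\epsilon(n,e^2)^{1/2})$
residue classes modulo $e^2$. Since $q\nmid n$, we have
$(n,e^2)^{1/2}\leq\min(e/q,Z^{1/2})$. Also $e\ll(ZD)^{1/4}$ by (5.6) and (5.9).

Combining these facts with (5.6) and (5.8), the contribution of a given $e$ is
\begin{align*}
&\ll D^\epsilon e\min\left(\frac eq,Z^{1/2}\right)
\left(\frac{\sqrt{ZA_1}}{e^2}+1\right)\left(\frac{\sqrt{ZA_2}}{e^2}+1\right)\\
&\ll D^\epsilon\left(\frac{Z\sqrt D}{qe^2}+\frac{\sqrt{ZA_2}}q+eZ^{1/2}\right)
\ll D^{1/2+\epsilon}\left(\frac Z{q^3}+\frac{Z^{1/2}}{q^2}
+\frac{Z^{3/4}}{D^{1/4}}\right).
\end{align*}
As $Z=q^{8/5}$ and $D\geq q^{10}$, the last bracket is $O(q^{-6/5})$. Summing
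over $e\mid c$ proves the proposition.
\end{proof}

\section{Evaluation of $\C(\sigma)$ for Shifts of Large Norm}

\begin{proposition}
If $\Nm(\sigma)>q^2$, then
$\C(\sigma)=\int F_1\int F_2+O(D^\epsilon q^{-\delta_0})$.
\end{proposition}

We keep the notation $\s,t$ of Section 5 and prove this in two steps.

\subsection{Reduction to a matrix coefficient}

For $v\in\mathbb S$ and $\xi\in B\otimes\R$, write $\xi=\xi^++\xi^-$, where
$\xi^+$ commutes and $\xi^-$ anticommutes with $v$. The quadratic form
$P_v(\xi)=\nrd\xi^++|\nrd\xi^-|$ is positive definite. Fix $v_0\in\mathbb S$ and
put $|\xi|^2=P_{v_0}(\xi)$. Fix representatives $b_1,\dots,b_H$ for
$B^\times\backslash\widehat B^\times/\widehat R^\times$. For a suitable constant
$C_R$, every point of height at most $Y$ has the form $[v,b_i]$ with $v$ in
\[
\Omega=\{av_0a^{-1}:a\in B\otimes\R,\ |\nrd a|=1,\ |a|^2\leq C_RY\}.
\]
The set $\Omega$ can be covered by $O(Yq^{2\delta_0})$ discs of radius
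$q^{-\delta_0}$. Let $\Omega_0$ be the set of their centres.

Identify $\mathbb P^1(\F_q)$ with the set of lines $y$ in $\OO_q/q\OO_q$. Choose
$p_y\in R_q$ such that $p_y\OO_q$ is the preimage of $y$. Then
$kp_yR_q^\times=p_{ky}R_q^\times$ for $k\in R_q^\times$. Choose
$p\in B_q^\times$ with $p\OO_q=\OO_{c/q,q}$, and define
\[
\Psi(\tau)=\mathbb E\,F_1(v_K,\tau pp_y)F_2(v_K,t\tau pp_y).
\]
The lattices $pp_y\OO_q$ are the neighbours of the parent of $\OO_q$. Averaging
(1.1) over $V_q$ therefore gives
\[
\C(\sigma)=\frac1h\sum_{\tau\in G}\Psi(\tau)+O(1/q).
\tag*{(6.1)}
\]

By Lemma 2.1, we may discard the $\tau$ for which $[v_K,\tau p]$ or
$[v_K,t\tau p]$ has height greater than $Y$, at a cost of $O(D^\epsilon/Y)$. For
each remaining class, fix an id\`ele $\tau$ and write
\[
\tau p=\gamma_1b_ik_1,\qquad t\tau p=\gamma_2b_jk_2,\qquad
v_l=\gamma_l^{-1}v_K\gamma_l\in\Omega,
\tag*{(6.2)}
\]
with $\gamma_l\in B^\times$ and $k_l\in\widehat R^\times$ for $l=1,2$. Let $g$ be
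the image of $k_2k_1^{-1}$ in $\mathrm{PGL}_2(\F_q)$. We call $(i,j,g)$ the
\emph{type} of $\tau$. With $\phi_{l,i,v}(y)=F_l(v,b_ip_y)$, we have
\[
\Psi(\tau)=\mathbb E\,\phi_{1,i,v_1}(y)\phi_{2,j,v_2}(gy).
\tag*{(6.3)}
\]
Lemma 2.2, applied with $m=q$ to $F_l-\int F_l$, shows that the two functions
in (6.3) have means $\int F_l+O(Y^{1/4}q^{-3/16})$.

Call $(i,j,g)$ \emph{exceptional} if (3.3) holds for the pair
$\phi_{1,i,v},\phi_{2,j,v'}$ for some $v,v'\in\Omega_0$. By Lemma 3.1, the number
of exceptional types is
\[
\ll q^{9/8}Y^2q^{4\delta_0}\leq q^{1.185}.
\tag*{(6.4)}
\]
If the type of $\tau$ is not exceptional, then (6.3) and the Lipschitz property
give
\[
\Psi(\tau)=\int F_1\int F_2+O(q^{-\delta_0}).
\tag*{(6.5)}
\]

\subsection{The frequency of a type}

Fix a type $(i,j,g)$, and let $L=B\cap b_j\widehat Rb_i^{-1}$. This is one of
finitely many lattices. For $\xi\in L$ put $w=b_j^{-1}\xi b_i\in\widehat R$. The
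$\xi$ for which $w_q\bmod q$ is a scalar multiple of $g$, possibly zero, form a
sublattice of index $q^3$. By Minkowski's theorem it contains some $\xi\neq0$
with $|\xi|\ll q^{3/4}$. Since $q$ is large, $\xi\notin qL$, so $w_q\bmod q$ is a
nonzero multiple of $g$. Hence $\nrd(w)\widehat\Z=n\widehat\Z$ for a positive
integer $n$ prime to $q$. Both $\xi$ and $n$ depend only on the type.

Let $\tau$ have this type, and put $\gamma=\gamma_2\xi\gamma_1^{-1}\in B$. By
(6.2),
\[
\tau^{-1}t^{-1}\gamma\tau=p\,(k_2^{-1}wk_1)\,p^{-1}.
\]
The element in parentheses lies in $\widehat R$ and is scalar modulo $q$. Thus
(5.3) holds, and $\nrd\gamma=\pm n\Nm\s$.

To bound the size of $\gamma$, write $v_l=a_lv_0a_l^{-1}$ as in the definition of
$\Omega$. Both $\gamma_1a_1$ and $\gamma_2a_2$ conjugate $v_0$ to $v_K$. Also
$|\nrd(\gamma_2\gamma_1^{-1})|\asymp\Nm\s$ by (6.2). It follows that
\[
P_{v_K}(\gamma)=|\nrd(\gamma_2\gamma_1^{-1})|\,|a_2^{-1}\xi a_1|^2
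\ll Y^2q^{3/2}\Nm\s.
\]
For large $q$ this is at most $Z\Nm\s$, so (5.2) holds with $n$ or $-n$.

By Proposition 5.1 and Siegel's bound, a given type occurs for a proportion
$O(D^\epsilon q^{-6/5})$ of the $\tau$. By (6.4), the exceptional types together
have proportion $O(D^\epsilon q^{-0.015})$. Since $\delta_0\leq1/100$,
Proposition 6.1 follows from (6.1) and (6.5). \qed

\subsection{Combining the two ranges}

An ideal of least norm in $\sigma$ is primitive. If $\Nm(\sigma)\leq q^2$, then
(1.2) follows from Proposition 4.1 and (4.1). Otherwise it follows from
Proposition 6.1. This proves Theorem 1.1. \qed

\section{Evaluation of the Galois Average}

Assume (1.3), and let $B$ be the definite algebra of discriminant $N^-$. For
each $c$ prime to $N$ there is a CM point $x$ of conductor $c$. By modularity
and the Jacquet--Langlands correspondence, $E$ gives a nonzero eigenfunction
$F:\X\to\Z$ that is independent of $v$. It has mean zero, and
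$T_\ell F=a_\ell F$ for $\ell\nmid N$, with $|a_\ell|\leq2\sqrt\ell$. We take
$F_1=F_2=F$. For a character $\chi$ of $G$, put
\[
P_\chi=\sum_{\tau\in G}\chi(\tau)F(x^\tau).
\]
Waldspurger's theorem \cite{Waldspurger} (see also \cite{Gross}) states that
$P_\chi\neq0$ implies $L(E/K,\chi,1)\neq0$.

Call a primitive invertible ideal $\s$ of $\OO$ \emph{symmetric} if $\s\OO_K$ is
equal to its conjugate. Call the pair $(c,q)$ \emph{admissible} if $q\mid c$,
$q^5\leq c^\flat$, and every primitive invertible ideal of norm at most $q$ that
is not symmetric has order at least $q^3$ in $G$.

\begin{proposition}
Let $\eta>0$, and let $c$ be large in terms of $E,K,\eta$. Suppose that $(c,q)$
is admissible and $q\geq c^\eta$. Then $L(E/K,\chi,1)\neq0$ for every primitive
character $\chi$ of $G$ with $|\ker\chi|\leq q^{\delta_0/2}$.
\end{proposition}

\begin{proof}
Let $n$ be the order of $\chi$, and put $m=|\ker\chi|$. Since $F$ takes rational
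values, the numbers $P_{\chi^a}$ with $(a,n)=1$ are Galois conjugate. It
suffices to prove that
\[
\mathcal M=\frac1{h\varphi(n)}\sum_{a\in(\Z/n\Z)^\times}|P_{\chi^a}|^2
=\sum_{\sigma\in G}w(\sigma)\C(\sigma)
\tag*{(7.1)}
\]
is nonzero, where $w(\sigma)$ is the average of $\chi^a(\sigma)$. If
$\chi(\sigma)$ has order $k$, then $w(\sigma)=\mu(k)/\varphi(k)$. Hence
\[
\sum_\sigma|w(\sigma)|=m2^{\omega(n)}\ll mc^\epsilon.
\tag*{(7.2)}
\]

For $\Nm(\sigma)>q$, Theorem 1.1 gives $\C(\sigma)\ll c^\epsilon q^{-\delta_0}$.
A class with $\Nm(\sigma)\leq q$ contains exactly one primitive ideal of norm at
most $q$. Indeed, the values of a binary form of discriminant $-D$ at two
independent vectors have product at least $D/4>q^2$. By Proposition 4.1 and
(7.2),
\[
\mathcal M=\sum_{\Nm\s\leq q}w(\s)M(\s)+O(mc^\epsilon q^{-\delta_0}),
\tag*{(7.3)}
\]
where $\s$ runs over primitive invertible ideals. There are at most $q^2$ terms.
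If $\s$ is not symmetric, then $\chi(\s)$ has order at least $q^3/m$, so
$w(\s)\ll mc^\epsilon q^{-3}$. These terms are absorbed by the error.

Primitive invertible ideals correspond bijectively to the elements of
$\widehat K^\times/\widehat\Q^\times\widehat\OO^\times$. The symmetric ones form
the finite subgroup
\[
\mathcal T=\prod_{\ell\mid D}\mathcal T_\ell,\qquad
\mathcal T_\ell=\{t\in K_\ell^\times:t/\bar t\in\OO_{K,\ell}^\times\}
/\Q_\ell^\times\OO_\ell^\times.
\]
An element of the kernel of $\mathcal T\to G$ comes from some
$\alpha\in K^\times$, and it is determined by the unit $\alpha/\bar\alpha$. The
kernel thus has order at most $6$. By (4.1) and (7.2), we may extend the sum in
(7.3) to all of $\mathcal T$:
\[
\mathcal M=\sum_{t\in\mathcal T}w(t)M(t)+O(mc^\epsilon q^{-\delta_0}).
\tag*{(7.4)}
\]

Let $s_\ell(j)$ be the eigenvalue on $F$ of the average over the sphere of radius
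$j$ in the tree. Thus
\[
s_\ell(0)=1,\qquad s_\ell(1)=\frac{a_\ell}{\ell+1},\qquad
s_\ell(2)=\frac{a_\ell^2-\ell-1}{\ell(\ell+1)}.
\]
Let $d(t)$ be the distance from $\OO_\ell$ to $t\OO_\ell$. Since $(D,N)=1$, every
character $\psi$ of $G$ satisfies
\[
\sum_{t\in\mathcal T}\psi(t)M(t)=\|F\|_2^2\prod_{\ell\mid D}\mathcal L_\ell,
\qquad
\mathcal L_\ell=\sum_{t\in\mathcal T_\ell}\psi(t)s_\ell(d(t)).
\]
Take $\psi=\chi^a$, which is primitive. If $\ell\nmid c$, then $\ell$ is ramified
and $\mathcal T_\ell$ has order $2$, so
\[
\mathcal L_\ell=1\pm\frac{a_\ell}{\ell+1}\geq1-\frac{2\sqrt2}3>\frac1{20}.
\]
If $\ell\mid c$, then $\psi$ is nontrivial on $V_\ell$. An element
$t\notin V_\ell$ moves the parent of $\OO_\ell$. For $u\in V_\ell$, the path from
$\OO_\ell$ to $tu\OO_\ell$ then passes through both parents, so $d(tu)$ does not
depend on $u$. Every nontrivial coset of $V_\ell$ therefore contributes $0$. As
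$d(u)=2$ for $1\neq u\in V_\ell$, we obtain
\[
\mathcal L_\ell=1-s_\ell(2)=\frac{(\ell+1)^2-a_\ell^2}{\ell(\ell+1)}\geq\frac16.
\]
The main term of (7.4) is consequently at least
$20^{-\omega(D)}\|F\|_2^2\gg c^{-\epsilon}$. The error is
$O(c^{\epsilon-\eta\delta_0/2})$. Choosing $\epsilon$ small gives
$\mathcal M>0$.
\end{proof}

\section{Non-vanishing for Typical Conductors}

The following lemma adapts arguments of Erd\H os and Murty \cite{EM} and of
Erd\H os, Pomerance, and Schmutz \cite{EPS}. Write $\exp G$ for the exponent of
$G$.

\begin{lemma}
Fix $0<\eta<1/8$. With $O(\eta X)+o(X)$ exceptions, the integers $c\leq X$ have
the following two properties.
\begin{enumerate}
\item[(a)] There are prime factors $q\in[X^{\eta^3},X^{\eta^2}]$ and
$r\geq X^\eta$ of $c$ such that $(c_1,q)$ is admissible whenever
$qr\mid c_1\mid c$.
\item[(b)] $|G_c|/\exp G_c\leq X^{o(1)}$.
\end{enumerate}
\end{lemma}

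\begin{proof}
By the upper bound sieve, only $O(\eta X)$ integers lack a prime factor in one
of the two ranges. The powerful part $c/c^\flat$ is at most $\log X$ for all but
$o(X)$ integers. We may thus assume that $r\,\|\,c$, and then
$c_1^\flat\geq r\geq q^5$.

Put $Q=X^{\eta^2}$. Consider the generators $\alpha$ of those powers
$\mathfrak a^k$ that are principal, where
$\mathfrak a\neq\bar{\mathfrak a}$ is an ideal of $\OO_K$,
$\Nm\mathfrak a\leq Q$, and $1\leq k\leq Q^3$. There are $O(Q^4)$ of them. Each
integer $(\alpha-\bar\alpha)/\sqrt{d_K}$ is nonzero and has $O(Q^3\log Q)$ prime
factors. The number of $c\leq X$ divisible by such a prime of size at least
$X^\eta$ is $O(X^{1-\eta}Q^7\log Q)=o(X)$, and we discard them.

Suppose now that an ideal $\s$ of $\OO_{c_1}$ violates admissibility. Then
$\s^k=\alpha\OO_{c_1}$ for some $k<q^3$. This $\alpha$ is one of the generators
above, with $\mathfrak a=\s\OO_K$. As $\alpha\in\OO_{c_1}$, the prime $r$ divides
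$(\alpha-\bar\alpha)/\sqrt{d_K}$, a contradiction. This proves (a).

For $\ell\nmid d_K$ put $n_\ell=\ell-(\frac{d_K}\ell)$. If also $\ell\,\|\,c$,
then $V_\ell$ is cyclic of order $n_\ell$. The product of these groups maps to
$G_c$ with kernel of order at most $3$, and the image has index $X^{o(1)}$
because $c/c^\flat\leq\log X$. Hence
\[
\frac{|G_c|}{\exp G_c}\leq X^{o(1)}\Pi(c),\qquad
\Pi(c)=\prod_{\substack{\ell<\ell',\ \ell\ell'\mid c\\(\ell\ell',d_K)=1}}
(n_\ell,n_{\ell'}).
\]
By the Brun--Titchmarsh inequality,
\[
\sum_{c\leq X}\log\Pi(c)
\leq X\sum_k\Lambda(k)\Biggl(\sum_{\substack{\ell\leq X\\k\mid n_\ell}}
\frac1\ell\Biggr)^2
\ll X(\log\log X)^2\sum_k\frac{\Lambda(k)}{\varphi(k)^2}.
\]
The last series converges. So $\log\Pi(c)\leq(\log\log X)^3$ with $o(X)$
exceptions, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
Choose $\eta$ so that Lemma 8.1 has at most $\epsilon X$ exceptions, and put
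$\delta=\eta^3\delta_0/4$. Let $c$ be prime to $N$ and not an exception. Since
$c\geq X^\eta$, we have $X^{o(1)}=c^{o(1)}$.

Let $\chi$ have order $n\geq c^{1-\delta}$ and conductor $c_1\mid c$. From
$n\leq|G_{c_1}|=c_1^{1+o(1)}$ we obtain $c/c_1\leq c^{\delta+o(1)}<q$. Hence
$qr\mid c_1$, and $(c_1,q)$ is admissible. The kernel of $\chi$ in $G_{c_1}$ has
order at most $c^{\delta+o(1)}\leq q^{\delta_0/2}$. Proposition 7.1, applied to
$c_1$ with $\eta^3$ in place of $\eta$, gives (i).

If $n\mid\exp G_c$, the number of characters of order $n$ is at most
\[
n\,|G_c|/\exp G_c\leq nc^{o(1)}.
\tag*{(8.1)}
\]
Summing over the $c^{o(1)}$ divisors $n<c^{1-\delta}$ gives (ii).

By (1.3), $E$ has a prime of multiplicative reduction, so it does not have
complex multiplication. For such a curve, Nekov\'a\v r proved that
$L(E/K,\chi,1)\neq0$ forces the $\chi$-part of $E(K[c])\otimes\mathbb C$ to
vanish \cite{Nekovar}; see also \cite{LV} for $(c,d_K)=1$. By (i),
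$E(K[c])\otimes\mathbb C$ is therefore spanned by the groups $E(L)$, where
$L/K$ is a cyclic subextension of degree $n<c^{1-\delta}$. By (8.1), there are
only $c^{o(1)}$ such fields.

Put $L'=L(E[2])$, and let $S$ be the set of places of $L'$ dividing $2N\infty$.
Complete $2$-descent \cite[Proposition X.1.4]{Silverman}, Minkowski's bound for
the class number $h_{L'}$, and the conductor--discriminant formula give
\[
\rank E(L)\leq2\bigl(|S|+\log_2h_{L'}\bigr)\ll n+\log|d_{L'}|\ll n\log c.
\]
Summing over $L$ proves (iii).
\end{proof}

\section{A conjecture for the remaining conductors}

Our argument needs a local torus that is polynomially large, yet small enough
for the count in Section 5. A prime conductor or a maximal order provides no
such torus. This is also why $\delta$ depends on $\epsilon$ in Theorem 1.2. For
powers of a fixed prime, one would need a version of Lemma 3.1 over
$\Z/\ell^k\Z$, and Section 4 would have to allow $e$ and $\Nm\s$ to share a prime
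factor. We expect these restrictions to be unnecessary, but we do not prove the
following statement.

\begin{conjecture}
There is an absolute $\delta>0$ such that, for every $K$ and $c$ as in Section 1
and every $\sigma\in G_c$,
\[
\C(\sigma)=\int_\X F_1\int_\X F_2
+O_R\bigl(\Nm(\sigma)^{-\delta}\|F_1\|\,\|F_2\|\bigr).
\]
\end{conjecture}

\section{Declaration on the use of generative AI}

This paper, including its proofs, was written by an AI system.

\end{document}
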